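\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\U}{\mathcal U}
\newcommand{\LL}{\mathcal L}
\newcommand{\bv}{\mathbf v}
\newcommand{\e}{\mathrm e}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\sloppy

\begin{center}
{\large\bf Large $N$ limit and topological expansion\\
of differential systems with fixed monodromy}

\vspace{20pt}
{\bf Abstract}
\end{center}

\noindent
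We consider rational differential systems of any order, with exponential
behaviour proportional to $N$ and monodromy independent of $N$. Under two
irreducibility conditions on the data, we prove that their solutions have a
large $N$ limit, described by a unique spectral curve with imaginary periods.
For polynomial systems with an off-critical curve we obtain a complete
expansion, given in genus zero by the topological recursion. This applies to the
two-matrix model with arbitrary complex potentials and contours, and it proves
the $N$-th root form of Nuttall's conjecture for Fuchsian systems.

\section{Introduction}

The Christoffel--Darboux kernel of a differential system $\Psi'=\mathcal D\Psi$
defines correlators $W_n$ through determinantal formulae. Berg\`ere and Eynard
\cite{BE} showed, in order $2$, that these obey loop equations. To conclude that
\begin{equation}\label{intro}
W_n\,dx_1\cdots dx_n\ \sim\ \sum_{g\ge0}N^{2-2g-n}\,\omega_{g,n},
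\end{equation}
with $\omega_{g,n}$ given by the topological recursion \cite{EO}, they had to
assume that an expansion exists, that it has no poles at the double points of
the limit curve, and that filling fractions are fixed. The loop equations have
since been extended to every order, and the assumptions have been checked for
many systems given as formal series in $1/N$ \cite{BBE,BEM}.

The systems which come from convergent integrals are not given in that way. For
the two-matrix model
\begin{equation}\label{2mm}
\int dM_1\,dM_2\ \e^{-N\Tr(V_1(M_1)+V_2(M_2)-M_1M_2)}
\end{equation}
there is a system of order $\deg V_2$ \cite{BEH,KM}, but its coefficients are
the unknowns of the problem. One knows only its behaviour at infinity and its
Stokes matrices, which do not depend on $N$. The first task is then to show that
there is a limit spectral curve at all. Since \cite{David}, it is expected to
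satisfy the Boutroux condition
\begin{equation}\label{boutroux}
\Re\oint y\,dx=0\qquad\text{on every cycle.}
\end{equation}

For orthogonal polynomials, that is in order $2$, the curve is provided by
\cite{Stahl,GR,Bertola,KS}, and the expansion by the steepest descent method
\cite{DKMVZ,BM}. The extension to higher order is one of the problems listed in
\cite{Deift}. For \eqref{2mm}, the leading order is known for real potentials
\cite{Guionnet}, steepest descent has been carried out for even potentials one of
which is quartic \cite{DKM}, and the $1/N$ expansion is known formally
\cite{CEO} and for small convex perturbations of the Gaussian model \cite{MS}.
In approximation theory the same problem is Nuttall's conjecture on
Hermite--Pad\'e polynomials \cite{Nuttall}. It has been treated in particular
geometries, see for instance \cite{AVY,MFS}, and when the Riemann surface is
known in advance \cite{KPSC}. Curves satisfying \eqref{boutroux} are constructed
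in every order in \cite{EOu}, but one still has to find the curve which belongs
to given monodromy data, and to prove that it governs the solutions.

Here we do this in every order. Theorem \ref{thlimit} gives the large $N$ limit.
It assumes no bound on the coefficients of the system and no regularity of the
curve. Theorems \ref{thexp} and \ref{thTR} give the complete expansion when the
curve is off-critical, and \eqref{intro} when it also has genus zero. Sections
\ref{sec2mm} and \ref{secHP} apply these results to the two-matrix model and to
Nuttall's conjecture.

The idea is to record, at each point $x$, the growth rate in $N$ of every
solution. We show that the smallest total growth rate of a basis is a
subharmonic function of $x$. Liouville's theorem makes it harmonic, and the case
of equality produces the curve. This was suggested by the description of WKB
limits as harmonic maps to Euclidean buildings \cite{KNPS}, and by the use of
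convex functions in \cite{GS}. Our proofs are elementary and do not use those
theories.

\section{From monodromy towards the spectral curve}

\subsection{Differential systems of order $r$}

Fix $r\ge2$ and a finite set $S\subset\mathbb P^1$ containing $\infty$, and put
$X=\mathbb P^1\setminus S$. The parameter $N$ runs over an infinite set of
positive integers. Constants $c,C>0$ do not depend on $N$.

\begin{definition}\label{defdata}
{\bf Monodromy data} consist of a local system of rank $r$ on $X$, whose space
of flat sections on the universal cover $\widetilde X$ is denoted $\V$, and, for
each $a\in S$, of:
\begin{itemize}
\item a variable $t$ with $x-a=t^q$, or $1/x=t^q$ if $a=\infty$;
\item a diagonal matrix $\theta$ of phases $\theta_i$, each the sum of a
polynomial in $1/t$ without constant term (its polar part) and of a real
multiple of $\log t$;
\item a constant matrix $L$ commuting with $\theta$;
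\item finitely many open sectors covering a punctured $t$-disc, each with a
determination of $\log t$ and a basis $\bv=(v_1,\dots,v_r)$ of flat sections.
\end{itemize}
None of these depends on $N$. On the overlap of two sectors, the rows
$\bv\,t^{-L}\e^{-N\theta}$ must differ by a right factor $1+O(\e^{-cN/|t|})$.
There must also be a harmonic function $h$ on $X$ with $h=\Re\Tr\theta+O(1)$
near each $a\in S$.
\end{definition}

The first requirement says that the changes of basis are Stokes matrices. The
second is the Fuchs relation.

\begin{definition}
A {\bf solution} is a non-zero morphism $\psi_N$ from the local system to the
holomorphic functions on $X$, such that in every sector
\begin{equation}\label{growth}
\psi_N(\bv)\,t^{-L}\,\e^{-N\theta}=O(t^{-m}).
\end{equation}
The integer $m$ is independent of $N$, but the implied constant may depend on
$N$ in any way. We normalize $\psi_N$ so that the maximum of its norm on a fixed
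closed disc of $\widetilde X$ is $1$.
\end{definition}

For example, each row of a fundamental matrix of a system with these data is a
multiple of a solution. Write $\theta_I=\sum_{i\in I}\theta_i$. We make two
hypotheses, which concern only the data.

\medskip\noindent
{\bf Hypothesis A:} {\it Stability. There is no pair formed by an invariant
subspace $0\ne\U\subsetneq\V$ and a subharmonic function
$\varrho\not\equiv-\infty$ on $X$ such that, in every sector,
$\varrho\le\Re\theta_I+O(1)$ whenever $(v_i)_{i\in I}$ is a basis of $\V/\U$.}

\medskip\noindent
{\bf Hypothesis B:} {\it No partial Fuchs relation. For $0<k<r$, no harmonic
function on $X$ equals $\Re\theta_{I(a)}+O(1)$ near each $a\in S$, with
$|I(a)|=k$.}

\medskip
Hypothesis A holds whenever the monodromy is irreducible. Hypothesis B holds if
the coefficients of the logarithms avoid finitely many hyperplanes. Both hold
without exception in sections \ref{sec2mm} and \ref{secHP}.

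\subsection{Weights}

\begin{definition}
A {\bf weight} is a function $\alpha:\V\setminus\{0\}\to\R$, extended by
$\alpha(0)=-\infty$, with $\alpha(zv)=\alpha(v)$ for $z\in\C^*$ and
$\alpha(v+v')\le\max(\alpha(v),\alpha(v'))$. A basis is {\bf adapted} to
$\alpha$ if $\alpha(\sum z_jv_j)=\max\{\alpha(v_j):z_j\ne0\}$. We put
\begin{equation}
|\alpha|=\min_{\rm bases}\ \sum_{j=1}^r\alpha(v_j).
\end{equation}
\end{definition}

A weight is the same thing as the filtration by the subspaces $\{\alpha\le s\}$.
The minimum is attained exactly at the adapted bases. These all give the same
$r$ numbers $\alpha(v_j)$, which we call the values of $\alpha$. Two flags always
have a common basis, so {\it any two weights have a common adapted basis}.
Computing in such a basis, we see that
\begin{equation}\label{compare}
\alpha\le\alpha'\quad\Longrightarrow\quad
0\le\alpha'-\alpha\le|\alpha'|-|\alpha|.
\end{equation}
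In each sector, let $u^0(x)$ be the weight with adapted basis $\bv$ and values
$\Re\theta_i$. For a family of weights $u(x)$ we write $u_v(x)=u(x)(v)$.

\begin{definition}\label{defharm}
A {\bf harmonic family} is a monodromy equivariant family of weights $u(x)$,
defined over the complement of a finite set $S'\supset S$, such that:
\begin{enumerate}
\item[(i)] locally, one basis is adapted to all the $u(x)$, and its values
$\Phi_j=u_{v_j}$ are harmonic functions;
\item[(ii)] $u$ is bounded near $S'\setminus S$, and $u=u^0+O(1)$ in every
sector.
\end{enumerate}
\end{definition}

\subsection{The large $N$ limit}

\begin{theorem}\label{thlimit}
Assume hypotheses A and B, and let $\psi_N$ be any sequence of solutions.
\begin{enumerate}
\item There is a harmonic family $u$, unique up to an additive constant. It
extends to a locally Lipschitz family on $\widetilde X$. For one choice of the
constant, and every $v\ne0$,
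\begin{equation}\label{limit}
\frac1N\log|\psi_N(v)|\longrightarrow u_v\qquad\text{in }L^1_{\rm loc}.
\end{equation}
\item For large $N$, the $\psi_N(v)$ form the solution space of an equation
$\psi^{(r)}+\sum_{j=1}^r N^ja_{j,N}\,\psi^{(r-j)}=0$. Its coefficients $a_{j,N}$
converge locally in measure to rational functions $a_j$ with poles only in $S$.
The polynomial
\begin{equation}
\mathcal E(x,y)=y^r+\sum_{j=1}^ra_j(x)\,y^{r-j}
\end{equation}
is irreducible, and depends only on the monodromy data.
\item Let $\Sigma$ be the compact Riemann surface of $\mathcal E=0$. There is a
single-valued harmonic function $\Phi$ on $\Sigma\setminus x^{-1}(S)$ with
$d\Phi=\Re(y\,dx)$, whose values over $x$ are the values of $u(x)$. Near $S$ its
branches are the $\Re\theta_i+O(1)$. In particular \eqref{boutroux} holds.
\end{enumerate}
\end{theorem}

Thus the zeroes of $\psi_N(v)$, each with mass $1/N$, have the limit
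distribution $\frac1{2\pi}\Delta u_v$. It is carried by the arcs where two
branches of $\Phi$ are equal.

To treat all $v$ at once, we take limits along a non-principal ultrafilter. We
shall find that they do not depend on it. The analytic input is the following
proposition, proved in appendix \ref{appA}.

\begin{proposition}\label{propwkb}
Along the ultrafilter, the equation of part 2 exists, and the $a_{j,N}$ converge
to rational functions $a_j$, locally uniformly off a finite set $S'$. Off $S'$,
the limits
\begin{equation}\label{defu}
u_v(x)=\lim\frac1N\log\max_{j<r}\big|\psi_N(v)^{(j)}(x)\big|
\end{equation}
are locally uniform, and define weights satisfying (ii). Locally,
\begin{equation}\label{localmax}
u_v(x)=\max_{1\le i\le s}\big(\Re\varphi_i(x)+c_i(v)\big),
\end{equation}
where $\varphi_1',\dots,\varphi_s'$ are the distinct roots of $\mathcal E$, and
each $c_i$ satisfies the axioms of a weight, with the value $-\infty$ allowed.
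\end{proposition}

\begin{proof}[Proof of theorem \ref{thlimit}]
{\it Step 1: $|u(x)|$ is harmonic.} Work on a disc where \eqref{localmax} holds.
For $\lambda\in\R^s$, define the weight
$\alpha_\lambda=\max_i(\lambda_i+c_i)$, and put $F(\lambda)=|\alpha_\lambda|$.

The function $F$ is convex. Indeed, given a segment, choose a basis $(v_j)$
adapted to the weights at both ends. Then $\sum_j\alpha_\lambda(v_j)$ is convex
in $\lambda$, is at least $F$, and equals $F$ at both ends.

The map $\lambda(x)=(\Re\varphi_i(x))_i$ is harmonic, so $|u(x)|=F(\lambda(x))$
is subharmonic. It is single-valued, because monodromy maps bases to bases. By
(ii), $|u|-h$ is bounded on $\mathbb P^1\setminus S'$. It is therefore constant.

\smallskip
{\it Step 2: $u$ satisfies (i).} Fix $x_0\notin S'$, put
$\lambda^0=\lambda(x_0)$, and let $\ell\le F$ be an affine function with
$\ell(\lambda^0)=F(\lambda^0)$. The function $(F-\ell)(\lambda(x))$ is harmonic,
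non-negative and zero at $x_0$, so it vanishes on the disc. Hence $F=\ell$ on the
convex hull of the image of the disc. By the maximum principle, $\lambda^0$ is in
the relative interior of this hull. So $F$ is affine on a segment
$\lambda^0+\tau\eta$, $|\tau|\le\varepsilon$, where
$\eta_i=\Re(z\varphi_i'(x_0))$. We choose $z\in\C$ so that the $\eta_i$ are
distinct.

Take a basis $(v_j)$ adapted at both ends of this segment. The convex function
$\sum_j\alpha_{\lambda^0+\tau\eta}(v_j)$ is at least the affine function $F$,
with equality at the ends. It thus equals $F$, and each of its terms
\[
\max_i\big(\lambda_i^0+\tau\eta_i+c_i(v_j)\big)
\]
is affine in $\tau$. Since the $\eta_i$ are distinct, the maximum at $\tau=0$ is
attained at a single index $i(j)$. For all $\lambda$ near $\lambda^0$ we then
have $\alpha_\lambda(v_j)=\lambda_{i(j)}+c_{i(j)}(v_j)$. The sum of these
functions is an affine majorant of the convex function $F$ which touches it at
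$\lambda^0$, so it equals $F$ near $\lambda^0$. The basis is therefore adapted
near $x_0$, with values $\Phi_j=\Re\varphi_{i(j)}+{\rm const}$.

\smallskip
{\it Step 3: the curve.} For any harmonic family, analytic continuation permutes
the germs $\Phi_1,\dots,\Phi_r$. Near $a\in S$ they are harmonic with polynomial
growth on a finite cover of the punctured disc. Each is thus the real part of a
polar part, plus a multiple of $\log|t|$, plus a bounded function. By (ii), the
ordered values of $u$ and $u^0$ differ by $O(1)$. Comparing along a generic ray,
we find that the $\Phi_j$ are the $\Re\theta_i+O(1)$, in some order.

The sum of the germs in one orbit is single-valued and bounded near
$S'\setminus S$, hence harmonic on $X$. By hypothesis B the orbit has $r$
elements. So the germs are distinct and are permuted transitively. Among germs
with the same differential, keep only the largest. This selects an invariant set,
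which must contain all the germs. Hence the $r$ differentials are distinct.

For the family \eqref{defu}, the $2\partial_x\Phi_j$ are roots of $\mathcal E$.
They are therefore all its roots, $\mathcal E$ is irreducible, and the $\Phi_j$
define the function $\Phi$ of part 3.

\smallskip
{\it Step 4: uniqueness.} Let $u,u'$ be harmonic families, and let $(v'_k)$ be a
local basis as in (i) for $u'$, with values $\Phi'_k$. Then
\begin{equation}\label{dist}
d(x)=\max_{v\ne0}(u_v-u'_v)=\max_k\,(u_{v_k'}-\Phi'_k)
\end{equation}
is subharmonic, since each $u_{v'_k}$ is the maximum of some of the $\Phi_j$. It
is single-valued and bounded, hence constant. Add a constant to $u'$ so that
$d=0$. Then $u\le u'$, and by \eqref{dist} some $\Phi_j$ equals some $\Phi'_k$ on
an open set. By transitivity the two families have the same values. So
$|u|=|u'|$, and \eqref{compare} gives $u=u'$.

\smallskip
{\it Step 5: regularity and convergence.} Near a point of $S'\setminus S$, apply
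\eqref{dist} to $u(x+z)$ and $u(x)$, with $z$ small. We get a bounded function,
subharmonic off two points, which is $O(|z|)$ on a fixed surrounding circle. It
is then at most $C|z|$ inside. So $u$ is Lipschitz, the roots of $\mathcal E$ are
locally bounded on $X$, and the $a_j$ have no poles there.

Let $\tilde u$ be the limit of $\frac1N\log|\psi_N(v)|$ in the sense of Hartogs'
lemma, recalled in appendix \ref{appA}. Clearly $\tilde u\le u_v$. That lemma and
Cauchy's inequalities bound $u_v(x)$ by the supremum of $\tilde u$ on any disc
around $x$. By upper semicontinuity, $\tilde u=u_v$. The normalization of
$\psi_N$ says that $\max_vu_v$ has maximum $0$ on the fixed disc, and this fixes
the additive constant. All limits are thus independent of the ultrafilter, and
hold along the whole sequence.
\end{proof}

\section{Topological expansion}\label{secexp}

We keep the assumptions of theorem \ref{thlimit}. In this section we also suppose
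that $S=\{\infty\}$, and that the polar parts of the $\theta_i$ are distinct. We
label the sheets in each sector so that $\Phi_i=\Re\theta_i+O(1)$. If sheet $i$
ends at a pole of $x$ of order $q_i$, we put $\ell_i=(q_i-1)/(2q_i)$.

\subsection{Off-critical spectral curves}

\begin{definition}
The spectral curve is {\bf off-critical} if:
\begin{itemize}
\item the zeroes of $dx$ (the branchpoints) are simple, have distinct images
under $x$, and are not zeroes of $dy$;
\item no two distinct points over $\C$ have the same $x$, the same $y$ and the
same $\Phi$.
\end{itemize}
\end{definition}

Double points of $\mathcal E=0$ are allowed, provided that the instanton action
$\int y\,dx$ between their two preimages has a non-zero real part.

We say that $\V=\bigoplus\V_P$ {\it splits} $u$ if the weight of each vector is
the largest of the weights of its components.

\begin{lemma}\label{lemlocal}
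\begin{enumerate}
\item In each closed subsector, for large $|x|$, the given basis $\bv$ is adapted
to $u$, and $u_{v_i}=\Phi_i$.
\item If the curve is off-critical, then near any $x_0\in\C$ there is a constant
decomposition $\V=\bigoplus_{x(P)=x_0}\V_P$ which splits $u$. The values of $u$
on $\V_P$ are the branches of $\Phi$ at $P$. If $P$ is a branchpoint, the two
branches cross along three arcs. In each of the three regions between them, the
smaller value is taken on a constant line of the plane $\V_P$, and these three
lines are distinct.
\end{enumerate}
\end{lemma}

The proof is in appendix \ref{appB}. From now on the curve is off-critical.

\subsection{A line bundle on the spectral curve}

By the lemma, the complement of the branch values is covered by charts, discs or
sectors, each with an adapted basis $\bv$ indexed by the sheets. On a connected
overlap, write $v'_j=\sum_iv_iC_{ij}$. If $C_{ij}\ne0$, then $\Phi_i\le\Phi_j$ on
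the whole overlap. For $i\ne j$ the inequality is strict, by the maximum
principle. Choose in each chart a holomorphic diagonal matrix $\varphi$ with
$\Re\varphi_i=\Phi_i$. Then
\begin{equation}\label{abelian}
\e^{N\varphi}\,C\,\e^{-N\varphi}={\rm diag}(C_{ii})+O(\e^{-cN})
\end{equation}
on compact sets. In closed subsectors of an unbounded overlap, the error is
$O(\e^{-cN|x|^c})$.

The matrices $C$ are triangular, so the $C_{ii}$ form a cocycle. They define a
rank one local system on $\Sigma$ minus the zeroes and poles of $dx$, independent
of $N$. This passage from flags to a local system is the one used for Legendrian
weaves \cite{CZ}, and is close to the abelianization of \cite{GMN}.

Consider collections of functions $s_i$ on the charts, such that the
$s_i\e^{N\varphi_i}$ transform with the factors $C_{ii}$. They are the sections
$s$ of a flat line bundle. Its multipliers stay in a compact set as $N$ varies,
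because the $\varphi_i$ change by imaginary constants. We shall see below that its
monodromy around a branchpoint is $-1$, so that the half-form $s\sqrt{dx}$ is
single-valued there. We require the same at infinity, which is a normalization of
the formal exponents.

\medskip\noindent
{\bf Hypothesis C:} {\it $s\sqrt{dx}$ has no monodromy around the poles of $x$.}

\medskip
The product of all the local monodromies is $1$, so it is enough to check this at
all poles but one. Let $\LL_N$ be the line bundle whose local sections are the
$s$ with $s\sqrt{dx}$ holomorphic. It has degree ${\rm genus}(\Sigma)-1$. It moves
linearly with $N$, through the multipliers $\e^{-N\oint y\,dx}$.

We call $N$ {\it admissible} if $\LL_N$ lies in a fixed compact subset of the
complement of the theta divisor. In genus zero, every $N$ is admissible.

For admissible $N$ the bundle $\LL_N$ has no cohomology, so
$x_*\LL_N\simeq\mathcal O(-1)^r$. Thus the sections of $\LL_N$ with poles bounded
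by those of $x$ form a space of dimension $r$, and a basis of it is a frame of
$x_*\LL_N$ over $\C$. Let $M(x)$ be the matrix whose rows are these $r$ sections,
evaluated on the $r$ sheets. By Serre duality, the columns of $M^{-1}$ play the
same role for $K_\Sigma\otimes\LL_N^{-1}$. In particular
\begin{equation}\label{Mgrowth}
\text{column $i$ of $M$ and row $i$ of $M^{-1}$ are }O(|x|^{\ell_i})
\text{ at infinity.}
\end{equation}
By compactness we can choose the bases so that all bounds are uniform in $N$.

\begin{theorem}\label{thexp}
Assume that the curve is off-critical and that hypothesis C holds. For large
admissible $N$ there is an entire invertible $\Psi_N(x):\V\to\C^r$ such that, in
closed subsectors,
\begin{equation}\label{normalized}
\Psi_N(x)\,v_i=O\big(|x|^{\ell_i}\,\e^{N\Re\theta_i}\big).
\end{equation}
Every entire row with these bounds is a constant combination of the rows of
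$\Psi_N$, and it is zero if it satisfies them with $\ell_i-1$ in place of
$\ell_i$. Locally uniformly in every chart,
\begin{equation}\label{expansion}
\Psi_N(x)\,\bv\,\e^{-N\varphi(x)}\ \sim\
\Big(1+\sum_{k\ge1}N^{-k}R_k(x)\Big)M(x).
\end{equation}
The $R_k$ are rational, vanish at infinity, and have poles only at the branch
values. They are bounded in $N$, and depend on it only through the multipliers.
\end{theorem}

\begin{proof}
We glue local solutions as in \cite{DKMVZ}, using a $\bar\partial$ problem as in
\cite{MM}. In each chart $\nu$, define $\Psi_\nu$ by
$\Psi_\nu\bv=M\e^{N\varphi}$. By \eqref{abelian},
$\Psi_\nu\Psi_{\nu'}^{-1}-1$ is exponentially small on overlaps.

Near the image $b$ of a branchpoint $P$, the two branches of $\Phi$ at $P$ are
$\Re(\phi\pm\frac23\zeta^{3/2})$. Here $\phi$ is holomorphic in $x$, and $\zeta$
is a local coordinate because $dy(P)\neq0$. Put $\jmath=\e^{2\pi i/3}$. Choose
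generators $e_0,e_1,e_2$ of the three lines of lemma \ref{lemlocal}, with
$e_0+e_1+e_2=0$, where $e_k$ belongs to the region
$|\arg(\jmath^k\zeta)|<\pi/3$. Since $\sum_k\jmath^k{\rm Ai}(\jmath^kz)=0$, the
rule
\[
e_k\ \longmapsto\ \e^{N\phi}
\begin{pmatrix}
N^{1/6}\,\jmath^{k}\,{\rm Ai}(\jmath^kN^{2/3}\zeta)\\
N^{-1/6}\,\jmath^{2k}\,{\rm Ai}'(\jmath^kN^{2/3}\zeta)
\end{pmatrix}
\]
defines a linear map on $\V_P$. Take its direct sum with the maps
$v_i\mapsto\e^{N\varphi_i}$ on the other summands, and call the result
$\Psi^{\rm Ai}$.

Two of the $e_k$ form an adapted basis of $\V_P$ on the union of their two
regions. The expansion of the Airy function, together with \eqref{abelian}, thus
gives in every chart near $b$
\[
\Psi^{\rm Ai}\,\bv\,\e^{-N\varphi}\sim\sum_{k\ge0}N^{-k}M_k ,
\]
where the rows of the $M_k$ are sections of the flat bundle. The two Airy rows of
$M_0$ are multiples of $\zeta^{-1/4}$ and $\zeta^{1/4}$. This shows that the
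monodromy at $P$ is $-1$, and that the rows of $M_0$ are a local frame of
$x_*\LL_N$. So $MM_0^{-1}$ is holomorphic and invertible at $b$. Put
$\Psi_b=MM_0^{-1}\Psi^{\rm Ai}$. On overlaps, $\Psi_b\Psi_\nu^{-1}$ has an
expansion $1+O(1/N)$ to all orders, with coefficients meromorphic at $b$.

Let $\widehat\Psi$ be the combination of the $\Psi_\nu$ and $\Psi_b$ with a fixed
finite partition of unity, which near infinity depends only on $\arg x$. It is
invertible for large $N$. The matrix
$B=\bar\partial\widehat\Psi\,\widehat\Psi^{-1}$ is $O(1/N)$ and decays rapidly at
infinity. It has a complete expansion in $1/N$, with coefficients supported in
annuli around the branch values. Hence
\[
R(x)=1-\frac1\pi\int_\C\frac{R(z)B(z)}{x-z}\,d^2z
\]
is solved by a Neumann series in the supremum norm. The solution is invertible,
is $1+O(1/x)$, and has a complete expansion. We have $\bar\partial R=-RB$, so
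$\Psi_N=R\widehat\Psi$ is entire. It satisfies \eqref{normalized} and
\eqref{expansion}. The $R_k$ are holomorphic off the branch values, meromorphic at
them and zero at infinity, so they are rational.

Finally, if a row $\psi$ satisfies \eqref{normalized}, then by \eqref{Mgrowth}
the entire function $\psi\Psi_N^{-1}$ is $O(\max_i|x|^{2\ell_i})=o(x)$. It is
thus constant. With $\ell_i-1$ in place of $\ell_i$, it tends to $0$ and vanishes.
\end{proof}

\subsection{Correlators and loop equations}

The matrix $\mathcal D_N=\Psi_N'\Psi_N^{-1}$ is entire with polynomial growth,
hence a polynomial. Let $p$ be sheet $i$ over $x$, and $p'$ be sheet $j$ over
$x'$, in charts with bases $\bv$ and $\bv'$. A star denotes the dual basis.

\begin{definition}
Following \cite{BE,BBE}, the kernel and the correlators are
\begin{gather}
K(p,p')=\frac{v_j'^{\,*}\,\Psi_N(x')^{-1}\,\Psi_N(x)\,v_i}{x-x'},\qquad
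W_1(p)=v_i^*\,\Psi_N^{-1}\Psi_N'\,v_i,\\
W_n(p_1,\dots,p_n)=(-1)^{n+1}\sum_{n\text{-cycles }\sigma}\
\prod_{a=1}^nK(p_a,p_{\sigma(a)}),\qquad n\ge2.
\end{gather}
\end{definition}

We have kept the double pole of $W_2$. By \eqref{expansion},
$\e^{-N(\varphi(p)-\varphi(p'))}K(p,p')\sqrt{dx\,dx'}$ has a complete expansion.
Its leading term is
\begin{equation}\label{szego}
\frac{\big(M(x')^{-1}M(x)\big)_{ji}}{x-x'}\,\sqrt{dx\,dx'}.
\end{equation}
As a function of $p$, this is the section of $\LL_N$ with a single normalized
simple pole at $p'$. It is thus the Szeg\H{o} kernel of $\LL_N$, a ratio of theta
functions divided by the prime form \cite{Fay}.

In the higher terms, a rational matrix is inserted between $M(x')^{-1}$ and
$M(x)$ in place of $1/(x-x')$. It is regular at $x=x'$, and it vanishes at
infinity in each variable. So these terms have poles only over the branch values.
At an unramified point over $b$ they have no pole, because the corresponding
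column of $\Psi^{\rm Ai}\bv\e^{-N\varphi}$, and the corresponding row of its
inverse, are constant. Hence {\it the higher terms have poles only at the
branchpoints}, and none at the double points.

Let $p\mapsto\bar p$ be the local involution at a branchpoint. A system of
differentials $\omega_n$ satisfies the {\it loop equations} if, at each
branchpoint, the functions
\begin{equation}\label{loop}
\frac{\omega_{n+1}(p,J)+\omega_{n+1}(\bar p,J)}{dx(p)},\qquad
\frac{\omega_{n+2}(p,\bar p,J)+\sum_{I\subset J}
\omega_{1+|I|}(p,I)\,\omega_{1+n-|I|}(\bar p,J\setminus I)}{dx(p)^2}
\end{equation}
are holomorphic in $p$. Suppose that $\Sigma$ has genus zero, with coordinate
$z$. Let $\omega_{g,n}$ be the differentials of \cite{EO} with
$\omega_{0,1}=y\,dx$ and $\omega_{0,2}=dz_1dz_2/(z_1-z_2)^2$. For $2g-2+n>0$ they
have poles only at the branchpoints. The series
$\sum_gN^{2-2g-n}\omega_{g,n}$ satisfy the loop equations \cite{BEO}, and this
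fixes our sign convention.

\begin{theorem}\label{thTR}
In the situation of theorem \ref{thexp}, suppose that $\Sigma$ has genus zero.
Then \eqref{intro} holds for every $n$, locally uniformly away from the branch
values and the diagonals.
\end{theorem}

\begin{proof}
The flat bundle is now independent of $N$. By the above, $W_n\,dx_1\cdots dx_n$
has an expansion
$\omega_n=N\delta_{n,1}\,y\,dx+\sum_{k\ge0}N^{-k}\omega_n^{[k]}$. Apart from the
double pole of $\omega_2^{[0]}$, a pole on a diagonal would be simple, and this is
excluded by symmetry. The kernel \eqref{szego} is $\sqrt{dz\,dz'}/(z-z')$, so
$\omega_n^{[0]}=\delta_{n,2}\,\omega_{0,2}$. For $k\ge1$, the poles of
$\omega_n^{[k]}$ are at the branchpoints.

We recall from \cite{BBE,BEM} why the loop equations hold. The non-connected
correlator is $\mathcal W_n=\det K(p_a,p_b)$, with $W_1$ on the diagonal. Let
$p^1,\dots,p^r$ be the points over $x$. The sums $\sum_i\mathcal W(p^i,J)$ and
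$\sum_{i\ne j}\mathcal W(p^i,p^j,J)$ involve the basis at $x$ only through the
identity of $\V$ and of $\Lambda^2\V$. They are thus holomorphic in $x$ off
$x(J)$. By the maximum principle, so are the coefficients of their expansions,
even at a branch value $b$. The same then holds for the connected parts.

In the first sum the unramified sheets are regular at $b$, which gives the first
condition in \eqref{loop}. In the second sum, the terms containing an unramified
sheet add up to a regular function, by the first condition. What remains is the
second condition.

Suppose now that \eqref{intro} fails. Let $k\ge1$ be the lowest order at which it
fails for some $n$, and let $\delta(p,J)$ be the difference of the two
coefficients. By \eqref{loop} at orders $N^{-k}$ and $N^{1-k}$, both
\[
\frac{\delta(p,J)+\delta(\bar p,J)}{dx}\qquad\text{and}\qquad
\frac{y(p)\,\delta(\bar p,J)+y(\bar p)\,\delta(p,J)}{dx}
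\]
are holomorphic at each branchpoint. Since $y(p)-y(\bar p)$ and $dx$ both have a
simple zero there, $\delta$ is holomorphic. In genus zero it must vanish, a
contradiction.
\end{proof}

\section{Two-matrix model}\label{sec2mm}

Let $V_1,V_2$ be complex polynomials of degrees $d_1+1$ and $d+1$, with
$d_1d>1$. Consider contours which go to infinity along rays where the leading term
of $V_1$ is positive, and let $(\gamma_a)$ be a basis of their homology classes.
Let $(\Gamma_b)$ be a basis of the corresponding space $H$ for $V_2$, which has
dimension $d$. For any matrix $\kappa\ne0$, put
\begin{equation}
(f,g)=\sum_{a,b}\kappa_{ab}\int_{\gamma_a}ds\int_{\Gamma_b}dw\
f(s)\,g(w)\,\e^{-N(V_1(s)+V_2(w)-sw)} .
\end{equation}
The partition function is $Z_N=\det\big((s^j,w^k)\big)_{0\le j,k<N}$. To define
the expectation $\langle O\rangle$ of a function of the eigenvalues
$s_1,\dots,s_N$ of $M_1$, apply the pairing in each $(s_i,w_i)$ to
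$O\prod_{i<j}(s_i-s_j)(w_i-w_j)$, and divide by $N!\,Z_N$. For real potentials
and real contours this is the model \eqref{2mm}.

Let $\pi_N$ be any non-zero polynomial of degree at most $N$ with
$(\pi_N,w^k)=0$ for $k<N$. It exists even if $Z_N=0$.

\begin{theorem}\label{th2mm}
\begin{enumerate}
\item For all $V_1,V_2,\kappa$ as above, the zeroes of $\pi_N$, each with mass
$1/N$, converge to a compactly supported probability measure $\mu$. There is a
compact connected Riemann surface with meromorphic functions $x$ and $Y$, whose
only poles are two points, where respectively
\[
Y=V_1'(x)-\frac1x+O(x^{-2}),\qquad x=V_2'(Y)-\frac1Y+O(Y^{-2}).
\]
All periods of $Ydx$ are imaginary, and $V_1'(x)-\int\frac{d\mu(s)}{x-s}$ is
almost everywhere a value of $Y$ over $x$.
\item Suppose that this curve, with $y=-Y$, is off-critical. Then $Z_N\ne0$ for
large admissible $N$. For $p,p'$ near the first pole, in closed sectors avoiding
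the contours,
\begin{equation}\label{ratio}
\Big\langle\frac{\det(x-M_1)}{\det(x'-M_1)}\Big\rangle
=(x-x')\,\e^{N(V_1(x)-V_1(x'))}\,K(p,p'),
\end{equation}
where $K$ has the complete expansion of section \ref{secexp}.
\item If in addition the genus is zero, then $Z_N\ne0$ for all large $N$, and in
the same region the cumulants satisfy
\[
\Big\langle\prod_{a=1}^n\Tr\frac1{x_a-M_1}\Big\rangle_c
-\delta_{n,1}NV_1'(x_1)+\frac{\delta_{n,2}}{(x_1-x_2)^2}\ \sim\
\sum_{g\ge0}N^{2-2g-n}\frac{\omega_{g,n}}{dx_1\cdots dx_n}.
\]
\end{enumerate}
\end{theorem}

\subsection{Monodromy data}

The following is a form of the Riemann--Hilbert problems of \cite{BEH,KM}. Define
\[
\mathcal A(x):H\to\C^d,\qquad
\Gamma\mapsto\Big(\int_\Gamma w^j\,\e^{-N(V_2(w)-xw)}\,dw\Big)_{0\le j<d}.
\]
This is a fundamental matrix of $V_2'(N^{-1}\partial_x)f=xf$, so it is invertible
for all $x$. For a polynomial $P$, let $\mathbf c(x)$ be the vector with entries
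$\mathbf c_j=\frac1{2\pi i}\big(\frac{P(s)}{s-x},w^j\big)$. Across $\gamma_a$, the
function $\mathcal A^{-1}\mathbf c$ jumps by $P\e^{-NV_1}$ times the constant
vector $\sum_b\kappa_{ab}\Gamma_b$.

We therefore take $S=\{\infty\}$ and $\V=\C v_0\oplus H^*$, and we attach to $P$
a row $\psi$ as follows. We put $\psi(v_0)=P\e^{-NV_1}$. For $\eta\in H^*$, we let
$\psi(\eta)$ be the entire continuation of $\eta(\mathcal A^{-1}\mathbf c)$ from
one fixed region. In any other region,
$\eta(\mathcal A^{-1}\mathbf c)=\psi(\eta+zv_0)$, with $z$ independent of $N$ and
of $P$.

Let $w_1,\dots,w_d$ be the roots of $V_2'(w)=x$. In a narrow sector at infinity,
the steepest descent contours give a basis of $H$ which is independent of $N$. In
that basis
\begin{equation}\label{saddle}
\mathcal A_{jl}(x)\sim w_l^{\,j}\,\Big(\frac{2\pi}{NV_2''(w_l)}\Big)^{1/2}
\e^{-N(V_2(w_l)-xw_l)},\qquad x\to\infty .
\end{equation}
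If necessary, rotate the tails of the $\gamma_a$ slightly so that they avoid the
sector. Let $v_1,\dots,v_d\in\V$ be the vectors for which $\psi(v_l)$ is the
$l$-th coordinate of $\mathcal A^{-1}\mathbf c$ in the sector. We take
$x=t^{-2d}$, $L=0$, and
\[
\theta_0=[-V_1(x)]_{\rm polar}+\log x,\qquad
\theta_l=[V_2(w_l)-xw_l]_{\rm polar}-\tfrac1d\log x .
\]
The right side of \eqref{saddle} and the $\e^{N\theta_i}$ are single-valued in
$t$. From one sector to the next, each $v_l$ changes by multiples of recessive
$v_{l'}$. It can also change by a multiple of $v_0$, but only in directions where
$\Re V_1\to+\infty$. There $\theta_0$ is the most recessive phase, since
$d_1d>1$. We choose the overlaps away from the directions where two $\Re\theta_i$
cross. Finally, $\Tr\theta$ is a polynomial in $x$. So these are monodromy data.

By \eqref{saddle}, for $\epsilon=0$ or $1$,
\begin{equation}\label{Pbound}
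\deg P\le N-\epsilon,\quad \mathbf c_j=O\big(|x|^{-\epsilon-(N-j)/d}\big)
\quad\Longrightarrow\quad
\psi(v_i)=O\big(|x|^{\ell_i-\epsilon}\e^{N\Re\theta_i}\big),
\end{equation}
where $\ell_0=0$ and $\ell_l=(d-1)/(2d)$.

\begin{lemma}\label{lemstable}
These data satisfy hypotheses A and B.
\end{lemma}

This is proved in appendix \ref{appC}.

\subsection{Proof of theorem \ref{th2mm}}

Integration by parts in $w$ replaces $s^kw^j$ in the pairing by a polynomial in
$w$ of degree $dk+j$. Hence $(s^k\pi_N,w^j)=0$ for $dk+j<N$, and for $P=\pi_N$ we
have $\mathbf c_j=O(|x|^{-1-(N-j)/d})$. By \eqref{Pbound} the row of $\pi_N$ is a
solution, and theorem \ref{thlimit} applies.

After a normalization, $\frac1N\log|\pi_N|$ converges to $u_{v_0}+\Re V_1$. By
part 1 of lemma \ref{lemlocal}, this function is harmonic near infinity, where it
is $\log|x|+O(1)$. Up to a constant, it is thus the potential of a compactly
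supported probability measure. The behaviour of $Y=-y$ at the poles follows by
differentiating the phases. This proves part 1.

Now let the curve be off-critical. Hypothesis C holds at the first pole, because
$v_0$ is the same in all sectors and $x^N$ is single-valued. It then holds at the
second. If $Z_N=0$, we can choose $\pi_N$ of degree less than $N$. Then
\eqref{Pbound} holds with $\epsilon=1$, which contradicts theorem \ref{thexp}.

Fix $x'$, and let $P(x)$ be the left side of \eqref{ratio}. It has degree at most
$N$, and $P(x')=1$. Antisymmetrizing over $N+1$ pairs of variables gives
$\big(\frac{P(s)}{s-x'},w^k\big)=0$ for $k<N$. As above, it follows that
$\big(\frac{s^kP(s)}{s-x'},w^j\big)=0$ for $dk+j<N$. So $\mathbf c(x')=0$, and
\eqref{Pbound} holds with $\epsilon=0$. By theorem \ref{thexp}, the row of $P$ is
a constant combination of the rows of $\Psi_N$. Its value at $x'$ identifies it as
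\[
\e^{-NV_1(x')}\ v_0'^{\,*}\,\Psi_N(x')^{-1}\,\Psi_N(x).
\]
Applying it to $v_0$ gives \eqref{ratio}.

For part 3, write $\rho(x,x')=\det(x-M_1)/\det(x'-M_1)$. When the density of the
$s_i$ is a Vandermonde determinant times a determinant $\det f_k(s_i)$, as here,
one has the algebraic identity \cite{ASW}
\[
\Big\langle\prod_a\rho(x_a,x'_a)\Big\rangle\,\det\frac1{x_a-x'_b}
=\det\frac{\langle\rho(x_a,x_b')\rangle}{x_a-x_b'} .
\]
Let $x_a'\to x_a$ as in \cite{BE}, and use \eqref{ratio}. The left side of part 3
becomes $W_n$, and theorem \ref{thTR} applies. \qed

\section{Hermite--Pad\'e polynomials}\label{secHP}

Let $f=(f_1,\dots,f_r)^t$ be a solution near infinity of a system $f'=A(x)f$. We
suppose that $A$ is rational, that all singularities are regular, and that
infinity is not singular. We also suppose that the $f_j$ are linearly independent
over $\C(x)$. The Hermite--Pad\'e polynomials of type I are any polynomials
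$Q_{j,N}$ of degree at most $N$, not all zero, with
\begin{equation}
\mathcal R_N=\sum_jQ_{j,N}\,f_j=O\big(x^{-(r-1)(N+1)}\big).
\end{equation}
Nuttall \cite{Nuttall} conjectured that their asymptotics are governed by an
abelian integral on some $r$-sheeted surface.

\begin{theorem}\label{thHP}
There are a compact connected $r$-sheeted cover of $\mathbb P^1$ and a
single-valued harmonic function $\Phi$ on it, singular only over infinity, with
the following properties. One branch of $\Phi$ is $-(r-1)\log|x|+O(1)$, and the
others are $\log|x|+O(1)$. After multiplying the $Q_{j,N}$ by a common constant,
we have in $L^1_{\rm loc}$
\[
\frac1N\log\max_j|Q_{j,N}|\to\max_i\Phi_i\quad\text{on }\C,\qquad
\frac1N\log|\mathcal R_N|\to\min_i\Phi_i\quad\text{near infinity.}
\]
Every analytic continuation of $\mathcal R_N$ also has an $N$-th root limit. In
particular, let $f_j=\prod_k(x-b_k)^{\alpha_{jk}}$ with $\sum_k\alpha_{jk}=0$, and
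suppose that no ratio $f_i/f_j$, $i\neq j$, is rational. Then, for any position of
the $b_k$, each $Q_{j,N}$ has a limit distribution of zeroes.
\end{theorem}

\begin{proof}
Let $\V$ be the solution space of the system, and let $\psi_N(v)$ be the product
of the row $(Q_{j,N})_j$ with the column $v(x)$. At a finite singularity, take
$\theta=0$, and take $L$ such that $\e^{2\pi iL}$ is the monodromy. At infinity,
take a basis with $v_1=f$, and put $\theta_1=-(r-1)\log x$ and $\theta_i=\log x$
for $i>1$. These are monodromy data with $h=0$, and $\psi_N$ is a solution.

For $|I|=k$ with $0<k<r$, the phase $\theta_I$ at infinity is $k\log x$ or
$(k-r)\log x$. No harmonic function on $\C$ behaves in that way, which gives
hypothesis B.

Let $\U$ be invariant, of codimension $k$ with $0<k<r$. The ratios of its
Pl\"ucker coordinates are single-valued with moderate growth, so they are
rational. All elements of $\U$ thus satisfy a linear relation over $\C(x)$, and so
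$f\notin\U$. We can then choose $I\ni1$ in hypothesis A. The function $\varrho$
would extend to a subharmonic function on $\C$ tending to $-\infty$, which is
impossible.

So theorem \ref{thlimit} applies. The row $(Q_{j,N})_j$ is $\psi_N$ times a matrix
independent of $N$, which gives the first limit. The continuations of
$\mathcal R_N$ are of the form $\psi_N(v)$. In the last example, so are the
$Q_{j,N}f_j$.
\end{proof}

\section{Conclusion}

When the monodromy does not depend on $N$, a limit spectral curve exists in every
order under hypotheses A and B, and it is characterized by definition
\ref{defharm}. For the systems of section \ref{secexp} with an off-critical curve
of genus zero, the properties assumed in \cite{BE} become consequences.

Several questions remain. We have not shown that off-critical curves are generic,
and we have not treated double scaling limits. In higher genus we have obtained a
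complete expansion and its leading term, but we have not identified the higher
terms with those of the non-perturbative topological recursion. Theorem
\ref{thHP} gives $N$-th root asymptotics only, and it needs the span of the $f_j$
over $\C(x)$ to be closed under differentiation.

\appendix
\bigskip
{\noindent\Large\bf Appendix}

\section{Proof of proposition \ref{propwkb}}\label{appA}

All limits are taken along the ultrafilter. We use Hartogs' lemma
\cite[Theorem 4.1.9]{Hormander}. It says that subharmonic functions on a
connected surface, locally bounded above, either tend to $-\infty$ locally
uniformly, or converge in $L^1_{\rm loc}$ to a subharmonic function. In the second
case, the limit of their maxima on a compact set is at most the maximum of the
limit.

Let $f_N$ be holomorphic on $\widetilde X$, and bounded by $\e^{CN}$ on each
compact set. We call $f_N$ {\it negligible} if $\frac1N\log|f_N|\to-\infty$. If
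this holds on one disc, it holds everywhere.

\subsection{Upper bounds}

Near $a\in S$, let $G_\nu$ be $t^m$ times the left side of \eqref{growth} in the
sector $\nu$. Glue these bounded rows into one row $G$, with a partition of unity
in $\arg t$. By definition \ref{defdata}, $|G_\nu|\le C|G|$ and
\[
|\bar\partial G|\le C\,|t|^{-1}\e^{-cN/|t|}\,\sup|G|
\]
on a fixed disc $|t|\le\delta$. Subtract from $G$ the Cauchy transform of
$\bar\partial G$, and apply the maximum principle. We obtain
$\sup|G|\le\max_{|t|=\delta}|G|+o(1)\sup|G|$.

Normalize $\psi_N$ for the moment by its maximum on a compact fundamental domain
over the complement of these discs. Then
\begin{equation}\label{upper}
|\psi_N(v_i)|\le\e^{CN}\,|t|^{-C}\,\e^{N\Re\theta_i}
\end{equation}
in every sector. Since the monodromy is fixed, $\psi_N$ is bounded by $\e^{CN}$ on
each compact subset of $\widetilde X$. It is not negligible, so the present
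normalization differs from the original one by a factor $\e^{O(N)}$. The same
bounds thus hold for the original one.

\subsection{The Wronskian is not negligible}

Let $\Omega_N^k(x)\in\Lambda^k\V^*$ send $v_1\wedge\dots\wedge v_k$ to the
Wronskian of $\psi_N(v_1),\dots,\psi_N(v_k)$. Let $k\ge1$ be the largest integer
for which $\Omega^k_N$ is not negligible. Suppose that $k<r$.

Put $f_j=\psi_N(e_j)$ for a basis $(e_j)$, ordered so that
$W={\rm Wr}(f_1,\dots,f_k)$ is not negligible. By Cartan's minimum modulus
theorem, $|W|\ge\e^{-CN}$ on some circle around a fixed point, whose radius lies
between two positive constants. For $j>k$, solve
$f_j^{(l)}=\sum_{i\le k}z_{ij}(x)f_i^{(l)}$, $0\le l<k$, on this circle. Then
\[
z_{ij}'=\pm\,{\rm Wr}(f_1,\dots,f_k,f_j)\
{\rm Wr}(f_1,\dots,\widehat{f_i},\dots,f_k)\,/\,W^2,
\]
which is smaller than any $\e^{-CN}$. Fix $x_1$ on the circle. The function
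$f_j-\sum_iz_{ij}(x_1)f_i$ is then smaller than any $\e^{-CN}$ on the circle, and
so it is negligible.

Hence $\psi_N$ is negligible on the unit sphere of a subspace $\U_N$ of
codimension $k$. Let $\varpi_N\in\Lambda^k\V^*$ be a unit Pl\"ucker vector of the
annihilator of $\U_N$. We have
\[
\Omega_N^k(x)=w_N(x)\,\varpi_N+\text{negligible},
\]
with $w_N$ scalar and not negligible. Put $\U=\lim\U_N$ and
$\varrho=\lim\frac1N\log\|\Omega_N^k\|$. The form $\Omega_N^k$ is equivariant under
a fixed monodromy. So $\varrho$ is single-valued, the line of $\lim\varpi_N$ is
invariant, and therefore $\U$ is invariant.

If $(v_i)_{i\in I}$ is a basis of $\V/\U$, then $\varpi_N(\bigwedge_Iv_i)$ has a
non-zero limit. Thus $\varrho=\lim\frac1N\log|\Omega_N^k(\bigwedge_Iv_i)|$. By
\eqref{upper} and Cauchy's inequalities, $\varrho\le\Re\theta_I+C$. This
contradicts hypothesis A, and so $k=r$.

\subsection{A WKB lemma}

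\begin{lemma}\label{lemwkb}
Let $\Lambda_N\to\infty$, and let $A_N\to A$ be holomorphic matrices converging
uniformly near $x_0$. Suppose that the distinct eigenvalues $\varphi_i'$ of $A$
are holomorphic and distinct at $x_0$, and take $\varphi_i(x_0)=0$. Then there are
bounded complementary projectors $\Pi_{i,N}\neq0$ such that, uniformly on a
smaller disc and for all non-zero solutions of $T'=\Lambda_NA_NT$,
\[
\log|T(x)|=\max_i\big(\Lambda_N\Re\varphi_i(x)+\log|\Pi_{i,N}T(x_0)|\big)
+o(\Lambda_N).
\]
\end{lemma}

\begin{proof}
We use Neishtadt's iteration \cite{Neishtadt}, and write $\Lambda=\Lambda_N$.
After a fixed gauge transformation, $A$ is block diagonal, with one block for each
$\varphi_i'$. Write $A_N=B+E$, with $B$ block diagonal and $E=o(1)$ off the
diagonal blocks. Solve $[B,Z]=-E$, with $\|Z\|\le C\|E\|$. The gauge
transformation $1+Z$ changes $A_N$ into
\[
B+(1+Z)^{-1}\big(EZ-Z'/\Lambda\big).
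\]
Shrink the radius by $C'/\Lambda$, with $C'$ large. By Cauchy's inequality, the
second term then has norm at most $\|E\|/2$. We can repeat this $c\Lambda$ times.
The total gauge transformation is $1+o(1)$, the blocks change by $o(1)$, and the
off-diagonal part becomes $O(2^{-c\Lambda})$.

On a disc of radius $\delta$, the transfer matrices and their inverses are at most
$\e^{C\delta\Lambda}$. For small $\delta$, Duhamel's formula shows that dropping
the off-diagonal part changes $|T(x)|$ by a factor $1+o(1)$.

Each block is $\varphi_i'$, plus a nilpotent matrix, plus $o(1)$. Given
$\varepsilon>0$, cut a radius into a bounded number of pieces, on each of which a
constant conjugation makes the nilpotent part smaller than $\varepsilon$. This
shows that it contributes a factor $\e^{o(\Lambda)}$ in both directions.
\end{proof}

\subsection{End of the proof}

Consider the $r\times r$ minors of the matrix
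$\big(\psi_N(e_i)^{(j)}\big)_{0\le j\le r}$. They all have the same multipliers.
By \eqref{growth}, for fixed $N$ they are $O(|t|^{-C}\e^{Nh})$, with $C$
independent of $N$. Let $\tilde h$ be holomorphic on $\widetilde X$ with real part
$h$. Up to sign, the minors are therefore
\[
z_N\,\e^{N\tilde h}\prod_{a\in S\setminus\{\infty\}}(x-a)^{\beta_{a,N}}\
p_{j,N}(x),\qquad 0\le j\le r,
\]
with bounded exponents $\beta_{a,N}$ and polynomials $p_{j,N}$ of bounded degree.
The differential equation is $\sum_jp_{j,N}\,\psi^{(r-j)}=0$, and the minor $j=0$
is the Wronskian. We choose $z_N$ so that $\|p_{0,N}\|=1$.

The Wronskian is not negligible, so $\frac1N\log|z_N|$ has a finite limit $c_0$.
Off $S$ and the zeroes of $\lim p_{0,N}$, we get
\begin{equation}\label{wronskian}
\tfrac1N\log|{\rm Wr}|\to h+c_0 .
\end{equation}
In particular, the Wronskian matrix and its inverse are locally bounded by
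$\e^{CN}$ there.

Put $\Lambda_N=\max(N,\max_{j\ge1}\|p_{j,N}\|^{1/j})$. The vector
$(\Lambda_N^{-j}\psi^{(j)})_{j<r}$ solves a companion system to which lemma
\ref{lemwkb} applies, off a finite set. If $\Lambda_N/N\to\infty$, the limit
matrix has a non-zero eigenvalue. The transfer matrix between two suitable fixed
points is then at least $\e^{c\Lambda_N}$. But it is at most
$\Lambda_N^C\e^{CN}$, a contradiction.

So $\Lambda_N=O(N)$, and the $a_{j,N}=N^{-j}p_{j,N}/p_{0,N}$ converge. Lemma
\ref{lemwkb} with $\Lambda_N=N$ gives \eqref{defu} and \eqref{localmax}.

By \eqref{wronskian} and Hadamard's inequality, $|u|\ge h+c_0$. By the upper
bounds, $u\le C$ near $S'\setminus S$, and $u\le u^0+C$ in the sectors. Since
$|u^0|=h+O(1)$, property (ii) follows from \eqref{compare}. \qed

\section{Proof of lemma \ref{lemlocal}}\label{appB}

\subsection{Near infinity}

The function $D=u_{v_i}-\Phi_i$ is bounded in the sector, and it is locally the
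maximum of some of the $\Phi_j-\Phi_i$. The polar parts are distinct, so
$|y_j-y_i|\ge c|x|^{c-1}$ for $j\ne i$.

Suppose that $D(x_1)>0$ at a large point $x_1$ of a closed subsector. Take a disc
of radius $\delta|x_1|$ around $x_1$ inside the sector, and let $k$ be half the
minimum of the $|y_j-y_i|$, $j\neq i$, on it. Since $k\delta|x_1|\to\infty$, the
function $D(x)-k|x-x_1|$ has its maximum at an interior point $x_2$. We have
$D(x_2)>0$. So near $x_2$ we have $D\ge\Phi_j-\Phi_i$ for some $j\ne i$, with
equality at $x_2$. This forces $|y_j-y_i|\le k$ at $x_2$, which is false.

Hence $u_{v_i}\le\Phi_i$ for all $i$. Since $\sum_i\Phi_i=|u|$, we have equality
and the basis is adapted.

\subsection{Near a finite point}

We work on a small punctured disc around $x_0$, where (i) holds. We group the
sheets according to the point $P$ to which they tend.

Let $s$ lie in a gap between the numbers $\Phi(P)$. The subspace $\{u(x)\le s\}$
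is locally constant, hence constant. Together with any complement it splits $u$,
and (i) holds on both summands. We may therefore assume that all the $\Phi(P)$ are
equal. The $y(P)$ are then distinct.

Cut a small circle around $x_0$ at two opposite points $x_\pm$, in a generic
direction. For sheets $i,j$ in different groups $P,P'$, the difference
$\Phi_i-\Phi_j$ is asymptotic to $\Re\big((y(P)-y(P'))(x-x_0)\big)$, together with
its derivative. It thus changes sign exactly once on each half-circle. Number the
groups so that the values increase at $x_+$. They then decrease at $x_-$. Let $J$
be the set of sheets in the first $k$ groups, and let $F_k$ be the subspace where
$u(x_+)$ takes the corresponding values.

We claim that, all along each half-circle, $F_k$ is spanned by the vectors
$(v_j)_{j\in J}$ of an adapted basis. This is true at $x_+$. Suppose that it is
true at a point $x$ where all values are distinct, and let $\bv'$ be adapted on an
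arc from $x$ to $x'$. The change of basis at $x$ is triangular. So $F_k$ has a
basis
\[
v_j'+\sum_{i\notin J}b_{ij}\,v_i',\qquad j\in J,
\]
where $b_{ij}\ne0$ only if $\Phi_i(x)<\Phi_j(x)$. Such a pair has already crossed,
and does not cross again. These vectors, with the $v_i'$ for $i\notin J$, are
therefore adapted up to $x'$. Finitely many steps prove the claim.

Thus the values of $u$ on $F_k$ are the $\Phi_j$, $j\in J$, on the whole circle.
Starting from $x_-$, we find in the same way a subspace $G_k$ on which the values
are the $\Phi_j$, $j\notin J$. Comparing values at $x_+$ gives
$\V=F_k\oplus G_k$. The values add up to $|u|$, so this sum splits $u$. The
subspaces are locally constant in the radius, hence independent of it. The $F_k$
increase and the $G_k$ decrease with $k$, so the $F_k\cap G_{k-1}$ give the
required decomposition.

The projection on $\V_P$ does not increase $u$, so it is triangular in a local
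adapted basis. The projections of the basis vectors with diagonal entry $1$ form a
local adapted basis of $\V_P$. At a branchpoint, the line of the smaller value is
thus constant in each region. Across an arc it changes from one vector of such a
basis to the other. Any two of the three regions are adjacent, so the three lines
are distinct. \qed

\section{Proof of lemma \ref{lemstable}}\label{appC}

The coefficient of $\log x$ in $\theta_I$ is
$\mathbf 1_{0\in I}-|I\setminus\{0\}|/d$. It vanishes only if $I$ is empty or
contains all indices. A harmonic function on $\C$ has a constant mean on the
circles $|x|={\rm const}$, so hypothesis B holds.

Suppose that $\U,\varrho$ violate hypothesis A. For large $|x|$, let
$\varrho_\U=\min_I\Re\theta_I$, where $I$ runs over the subsets which give a basis
of $\V/\U$. This is the sum of the values of the weight induced by $u^0$ on
$\V/\U$. It is the same in overlapping sectors, and it is superharmonic.

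The function $\varrho-\varrho_\U$ is subharmonic and bounded above on a punctured
$t$-disc, so its Laplacian has finite mass near $t=0$. Since $\Delta\varrho\ge0$,
the measure $-\Delta\varrho_\U$ has finite mass as well. Hence $\varrho_\U$ is the
real part of one polynomial in $1/t$, up to an error whose $L^1$ mean on circles
is $O(\log(1/|t|))$. So the minimizing $\theta_I$ has the same polar part on all
generic rays.

On a generic ray, any two $\Re\theta_i$ differ by at least $c/|t|$. The minimizing
set is given by the greedy algorithm, and every other basis exceeds it by at least
$c/|t|$. Two minimizing sets with the same polar part in one sector are therefore
equal. So one set $I$ is minimizing on all generic rays.

On such a ray the weight $u^0$ depends only on $x$, so $I$ is invariant under the
cyclic permutation of $w_1,\dots,w_d$. Thus $I=\{1,\dots,d\}$ or $I=\{0\}$.

In the first case, the mean of $\varrho$ on large circles is at most
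$-\log|x|+O(1)$. This is impossible for a subharmonic function on $\C$.

In the second case $\U$ is a hyperplane. Consider the $d_1+1$ sectors where
$\Re V_1\to-\infty$. There $\theta_0$ is the largest phase, so $I=\{0\}$ forces
$v_1,\dots,v_d\in\U$. The span of $v_1,\dots,v_d$ is then the same in all these
sectors. This says that the total jump of $\mathcal A^{-1}\mathbf c$ between any
two of them vanishes. The class $\sum\kappa_{ab}\,\gamma_a\otimes\Gamma_b$ is then
zero, which contradicts $\kappa\ne0$. \qed

\end{document}
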